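\documentclass[10pt,leqno]{article}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheoremstyle{titled}{\bigskipamount}{\medskipamount}{}{}{\bfseries}{.}{\newline}
  {\thmname{#1}\thmnumber{ #2}\thmnote{: #3}}
\theoremstyle{titled}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{notn}[thm]{Notation}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{mainthm}{Theorem}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\Sg}{\mathfrak S}
\newcommand{\e}{\mathbf e}
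\newcommand{\eps}{\varepsilon}
\newcommand{\tp}[1]{{}^t\!#1}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mass}{m}
\DeclareMathOperator{\im}{Im}

\title{The Green--Griffiths--Lang conjecture for\\ Siegel modular varieties of large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Abstract}

We prove the Green--Griffiths--Lang conjecture for the coarse moduli space $\A_g$ of principally polarised abelian varieties, with no level structure, for all sufficiently large $g$. There is a cusp form such that the Satake compactification is Kobayashi hyperbolic modulo its zero set, and every subvariety not contained in this set is of general type.

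\section{Introduction}

Let $\Lambda:=\Z^{2g}$ carry the standard symplectic form $\langle\ ,\ \rangle$ and put $V:=\Lambda\otimes\Q$ and $\Gamma:=\Sp(2g,\Z)$. The quotient $\A_g:=\Gamma\backslash\Sg_g$ of the Siegel upper half space is the coarse moduli space of principally polarised abelian varieties and has dimension $d_g:=\frac12g(g+1)$. We write $\A_g^*$ for its Satake compactification and $\lambda$ for the ample $\Q$-line bundle of modular forms of weight~1.

The conjecture of Green, Griffiths and Lang (\cite{GG}, \cite{La}) says that a projective variety of general type has a proper closed subset $Z$ which contains all non-constant entire curves and all subvarieties of positive dimension that are not of general type. Lang also predicted Kobayashi hyperbolicity modulo $Z$, which means that two distinct points have positive Kobayashi distance unless both lie in $Z$. By theorems of Tai, Freitag and Mumford (\cite{Tai}, \cite{Fr}, \cite{Mu83}) the variety $\A_g^*$ is of general type for $g\geq7$, so the conjecture applies to it.

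Much is known once a full level-$n$ structure is added. After work of Nadel \cite{Na}, Rousseau \cite{Ro} and Brunebarbe \cite{Br}, the conjecture holds for $n>6g$ with $Z$ equal to the boundary, and Cadorel \cite{Ca} proved that it holds for some $Z$ as soon as $n\geq54$, whatever the genus.

Without level structure, Weissauer \cite{Wei} obtained general type for subvarieties of codimension at most $g-13$. Cadorel \cite{Ca} raised this to $g-12$ for subvarieties not lying in the boundary or the singular locus. Cadorel, Rousseau and Taji \cite{CRT} gave a criterion for singular quotients and applied it to Hilbert modular varieties. For $\A_g$ such criteria need a cusp form of slope less than $2/g$, whereas Tai's dimension count gives a slope of about $4\pi^2e/g$ (see \cite{Gr}); the ratio $2\pi^2e$ is the source of the level 54. A proof of the conjecture for surfaces has just been announced in \cite{Surf}, and Farkas \cite{Fa} has bounded the genus of curves through a general point of $\mathcal M_g$. To our knowledge the conjecture has not been established for $\A_g^*$ for any $g\geq7$. We prove it for all large $g$.

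\begin{mainthm}
Let $\eps>0$ and let $g$ be sufficiently large in terms of $\eps$. There is a non-zero cusp form for $\Sp(2g,\Z)$ whose zero set $Z\subset\A_g^*$ has the following properties.
\begin{itemize}
\item[(a)] Every irreducible subvariety $X\not\subset Z$ of positive dimension is of general type, and its desingularisations have big cotangent bundle.
\item[(b)] $\A_g^*$ is Kobayashi hyperbolic modulo $Z$. In particular, $Z$ contains all non-constant entire curves.
\item[(c)] If $C$ is a smooth projective curve of genus $q$ and $f:C\to\A_g^*$ is non-constant with $f(C)\not\subset Z$, then $\deg f^*\lambda\leq(1+\eps)\,g\,(q-1)$.
\end{itemize}
\end{mainthm}

As in \cite{Na}, \cite{Ro} and \cite{CRT}, we multiply an invariant metric by a small power of the norm of a cusp form. However, we measure tangent vectors by their minors. These have poles bounded essentially by the rank of $\gamma-1$, where $\gamma$ is the local monodromy. We therefore need a cusp form whose order of vanishing, divided by its weight, is a large multiple of this rank for every $\gamma$. An inequality of Barnes--Cohn type reduces this to conditions on the determinants of the Fourier indices and to weighted vanishing along certain fixed loci. We show that these conditions are far fewer than the cusp forms.

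We write $\e(x):=e^{2\pi ix}$, $Y:=\im\tau$, and $\|F\|^2:=|F|^2\det Y^k$ for a form $F$ of weight $k$. All weights of modular forms for $\Gamma$ are even. The unit disc is $\Delta$ and the $n$th cyclotomic polynomial is $\Phi_n$. A cotangent bundle is called big if $\cO(1)$ is big on the bundle of tangent lines. Constants implied by $O(\cdot)$ depend at most on the parameter $K$ of Definition~\ref{deep}, and in particular not on $g$. The symbol $o(1)$ refers to $k\to\infty$ with $g$ fixed. In local estimates, $C$ denotes constants that do not depend on the point.

\section{Vanishing along punctured discs}

A map from a disc to $\A_g^*$ need not lift to $\Sg_g$ where it meets the boundary or the singular locus, and its differential may have a pole there. In this section we give conditions under which the zero of a cusp form outweighs this pole.

\begin{notn}\label{notation}
Let $\E\subset V_\C\times\Sg_g$ be the Hodge bundle, spanned by the columns of $\binom\tau1$, with Gram matrix $2Y$. Then $\lambda=\det\E$, and the cotangent bundle is $\Sym^2\E$: a tangent vector $\xi$ is the symmetric form $\xi(e,e')=\langle\partial_\xi e,e'\rangle$ on $\E$. Denote its singular values by $s_1\geq\dots\geq s_g$ and put
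$$P_p(\xi):=s_1^2\cdots s_p^2,\qquad \omega(\xi):=s_1^2+\dots+s_g^2 .$$
These functions are invariant under $\Sp(2g,\R)$. The curvature of $\E$ in the direction $\eta$, evaluated on a vector $e$, is $|\eta e|^2$, where $\eta e:=\eta(e,\cdot)$. In particular $\omega$ is the Levi form of $-\log\det Y$.
\end{notn}

\subsection{Monodromy}

\begin{defi}[Monodromy elements]
We call $\gamma\in\Gamma$ a \emph{monodromy element} if $(\gamma^d-1)^2=0$ for some $d\geq1$ and the eigenvalue $1$ occurs at least as often as $-1$. Write $\gamma=\sigma(1+N)$ for the Jordan decomposition, so that $\sigma\in\Sp(2g,\Q)$ has finite order and $N^2=0$. Put $V_n:=\ker\Phi_n(\sigma)$ and $\Lambda_n:=\Lambda\cap V_n$, let $\pr_n$ be the projection of $V=\bigoplus V_n$ onto $V_n$, and define
$$j=j(\sigma):=2g-\dim V_1,\qquad r=r(\gamma):=\operatorname{rank}(N|_{V_1}).$$
Let $\Sigma$ be the set of all $\sigma\neq1$ that arise in this way.
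\end{defi}

Note that $j=r=0$ only for $\gamma=1$. Also, $V_n\neq0$ implies $\varphi(n)\leq2g$ and hence $n\leq8g^2$.

\begin{exa}
The elements of $\Sigma$ need not be integral. Let $\gamma$ be the translation of $\tau_{1,1}$ by 1, followed by the cyclic permutation of the $g$ indices. Then $\gamma^g$ is the translation by the unit matrix, so $N$ and $\sigma$ have denominator $g$. Here $r=1$ and $j=2g-2$.
\end{exa}

We use the monodromy theorem and the nilpotent orbit theorem \cite{Schm} in the following form.

\begin{thm}[Nilpotent orbits]\label{orbit}
Let $\tau:\Sg_1\times\Delta^l\to\Sg_g$ be holomorphic with $\tau(w+1,y)=\gamma\tau(w,y)$ for some $\gamma\in\Gamma$. After a change of sign, $\gamma$ is a monodromy element. Let $d$ be the order of $\sigma$. After applying an element of $\Gamma$ we have $N=\left(\begin{smallmatrix}0&S\\0&0\end{smallmatrix}\right)$ with $S\geq0$, and
$$\tau(w,y)=wS+\psi(u,y),\qquad u:=\e(w/d),$$
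where $\psi$ is holomorphic at $u=0$. There are $w_0,c_0>0$ such that $\im(w'S+\psi(u,y))\geq c_01_g$ whenever $\im w'\geq w_0$ and $(u,y)$ is close to $0$.
\end{thm}

For the rest of this section we keep this situation, put $z:=\e(w)=u^d$ and $\zeta:=\e(1/d)$, and work near $(z,y)=0$. Since $\sigma$ commutes with $N$, we have
\begin{equation}\label{equiv}
w'S+\psi(\zeta u,y)=\sigma\big(w'S+\psi(u,y)\big).
\end{equation}

\subsection{Zeros of cusp forms}

\begin{defi}[Deep cusp forms]\label{deep}
Let $K\geq1$. A cusp form $F=\sum a(T)\e(\tr T\tau)$ of weight $k$ for $\Gamma$ is \emph{$K$-deep} if it satisfies the following two conditions.
\begin{itemize}
\item[(V1)] If $a(T)\neq0$, then $\det(\tp BTB)\geq(Kk)^t$ for all $1\leq t\leq g$ and all primitive $B\in\Z^{g\times t}$.
\item[(V2)] If $\sigma\in\Sigma$ has order $d$ and $\phi:(\C,0)\to\Sg_g$ is a holomorphic germ with $\phi(\e(1/d)u)=\sigma\phi(u)$, then $F\circ\phi$ vanishes to order at least $dKk\,j(\sigma)$.
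\end{itemize}
\end{defi}

Barnes and Cohn \cite{BC} bound the inner product of two positive forms by means of their determinants. Schellhammer \cite[Section~2.2]{Sche} extends this to other lattices of forms by keeping track of the least possible determinant of the second form. We do the same for the non-integral matrix $S$.

\begin{lem}[Inner products]\label{inner}
Let $r\geq1$, and let $T>0$ satisfy the inequalities in (V1). Then $\tr(TS)\geq4^{-j/r}Kkr$.
\end{lem}
\begin{proof}
We have $N\pr_1=\left(\begin{smallmatrix}0&S_1\\0&0\end{smallmatrix}\right)$ with $S_1$ symmetric of rank $r$. The spaces $V_n$ are orthogonal for the semi-definite form $\langle Nx,x\rangle$, so $0\leq S_1\leq S$. Write $S_1=BR\,\tp B$ with $B\in\Z^{g\times r}$ primitive and $R>0$ rational. Then $N\pr_1\Lambda=BR\Z^r$. By Lemma~\ref{glue}(a) this lattice contains $N\Lambda_1=(\gamma-1)\Lambda_1\subset B\Z^r$ with index at most $4^j$. Hence $\det R\geq4^{-j}$, and the inequality between the arithmetic and geometric means gives
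\[\tr(TS)\geq\tr(\tp BTB\,R)\geq r\big(\det(\tp BTB)\det R\big)^{1/r}\geq4^{-j/r}Kkr.\qedhere\]
\end{proof}

\begin{thm}[Order of vanishing]\label{zeros}
If $F$ is $K$-deep, then $|F(\tau(w,y))|\leq C|z|^{Kk\max\{j,r\}/4}$.
\end{thm}
\begin{proof}
The Fourier series converges absolutely and uniformly on $Y\geq c_01_g$, so $F$ is bounded there. This settles the case $j=r=0$.

Suppose that $r\geq j$ and $r\geq1$. Since $Y\geq(\im w-w_0)S+c_01_g$, the claim follows by applying Lemma~\ref{inner} to each term of the Fourier series.

Suppose that $j>r$. The function $F(w'S+\psi(u,y))$ is bounded for $\im w'\geq w_0$ and $(u,y)$ in a fixed polydisc. By \eqref{equiv} and (V2) it vanishes to order at least $dKkj$ in $u$, for every fixed $w'$ and $y$. The Schwarz lemma bounds it by $C|u|^{dKkj}$ uniformly in $w'$ and $y$. Now put $w'=w$.
\end{proof}

\subsection{Poles of the differential}

The next estimate is a local counterpart of the refined Arakelov inequalities in which a singular fibre contributes the rank of its monodromy; see \cite{GGK}.

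\begin{lem}[Order of the poles]\label{poles}
If the tangent vector $\xi$ is bounded in the coordinates $(z,y)$, then $P_p(d\tau(\xi))\leq C|z|^{-2(j+r)}$ for all $p$.
\end{lem}
\begin{proof}
The columns of $\binom\psi1$ span a vector bundle $\Psi$ on the $(u,y)$-polydisc with $\Psi(\zeta u,y)=\sigma\Psi(u,y)$. Its fibre at $0$ is a $\sigma$-stable Lagrangian space, so it meets $V_1\otimes\C$ in dimension $g-j/2$. By averaging we find a holomorphic frame $b_1,\dots,b_g$ of $\Psi$ with $b_\alpha(\zeta u,y)=\sigma b_\alpha(u,y)$ for $\alpha\leq g-j/2$.

The frame $\exp(wN)b_\alpha$ of $\tau^*\E$ differs from $\binom\tau1$ by a matrix that is holomorphic and invertible in $(u,y)$. In this frame $\partial_w\tau$ has the bounded entries
$$\big\langle Nb_\alpha+\tfrac{2\pi i}{d}\,u\,\partial_ub_\alpha,\ b_\beta\big\rangle .$$
For $\alpha,\beta\leq g-j/2$ they are invariant under $u\mapsto\zeta u$, hence holomorphic in $(z,y)$. At $z=0$ this block has rank at most $r$, because the vectors $b_\alpha(0,y)$ concerned lie in $V_1\otimes\C$. The remaining entries occupy $j/2$ rows and $j/2$ columns.

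Now $\partial_z=(2\pi iz)^{-1}\partial_w$, and $\partial_y\tau$ is bounded. Thus $d\tau(\xi)=z^{-1}A+A'$ with $A$ and $A'$ bounded and $\operatorname{rank}A\leq j+r$. Since $Y\geq c_01_g$, we get $s_i\leq C/|z|$ for all $i$ and $s_i\leq C$ for $i>j+r$.
\end{proof}

\begin{cor}\label{local}
Let $0<\eps\leq\frac12$, let $F$ be $(12/\eps)$-deep and put $W:=\|F\|^{2\eps/k}$. If $\gamma\neq1$, then $W\cdot P_p(d\tau(\xi))\leq C|z|$ for all $p$ and all bounded $\xi$.
\end{cor}
\begin{proof}
We have $\det Y\leq C|\log|z||^g$. By Theorem~\ref{zeros} and Lemma~\ref{poles} the product is at most $C|z|^{6\max\{j,r\}-2(j+r)}|\log|z||^g$, and the exponent of $|z|$ is at least 2.
\end{proof}

\section{How to find a deep cusp form}

Both (V1) and (V2) are linear conditions, and we count them as Tai \cite{Tai} does for the boundary of corank~1. For a quotient of dimension $l$ we define the volume as the integral of $c_1(\lambda)^l/l!$; a point has volume 1. Put $v_h:=\vol(\A_h)$. The space of cusp forms of weight $k$ has dimension $(1+o(1))v_gk^{d_g}$. By Siegel's formula (see \cite{Si43}, \cite{Tai}) we have $v_0=1$, $v_1=\frac1{12}$ and
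$$v_h/v_{h-1}=2^{h-1}(h-1)!\,\zeta(2h)(2\pi)^{-2h}\qquad(h\geq2).$$
As $g^he^{-g}\leq h!\leq g^h$ for $h\leq g$, it follows that
\begin{equation}\label{volumes}
v_{h'}/v_h=g^{(h'^2-h^2)/2}\exp O\big(g(h'-h)\big)\qquad(0\leq h\leq h'\leq g).
\end{equation}
The \emph{cost} of a set of linear conditions is the upper limit, as $k\to\infty$, of their codimension in the space of cusp forms divided by $v_gk^{d_g}$. Finitely many sets of conditions whose costs add up to less than 1 are satisfied by some non-zero cusp form.

\subsection{Conditions at the boundary}

\begin{thm}[Cost of (V1)]\label{cost1}
The cost of (V1) is at most $\sum_{t=1}^gg^{-gt/4}\exp O(gt)$.
\end{thm}
\begin{proof}
Put $h:=g-t$ and split $\tau$ into diagonal blocks $\tau_1\in\Sg_t$, $\tau_2\in\Sg_h$ and an off-diagonal block $\tau_{12}$. Expand $F=\sum_R\phi_R(\tau_2,\tau_{12})\e(\tr R\tau_1)$, where $R$ runs through the positive half-integral $t\times t$ matrices. Since $a(T)$ is invariant under $\GL(g,\Z)$, condition (V1) says that $\phi_R=0$ for all $t$ and all Minkowski-reduced $R$ with $\det R<(Kk)^t$. For $t\geq2$ we may omit those $R$ whose minimum is less than $Kk$, as they are covered by the case $t=1$.

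The remaining matrices $R/k$ lie in a bounded semi-algebraic set. Their number is therefore at most $(1+o(1))2^{t(t-1)/2}m_t(Kk)^{d_t}$, where
$$m_t=\frac2{t+1}\prod_{i=1}^t\pi^{-i/2}\Gamma(\tfrac i2)\prod_{i=2}^t\zeta(i)\leq g^{t^2/4}\exp O(gt)$$
is Minkowski's volume of the reduced matrices of determinant at most 1 (see \cite{Si89}).

Fix $R$. The theta decomposition \cite{Zi} writes $\phi_R$ as a combination of $\det(2R)^h$ theta series, with a vector of coefficients $f(\tau_2)$. The theta series are orthogonal on each fibre. Hence the mean value over a fibre of the invariant function
$$|\phi_R|^2\det Y_2^k\exp\big(-4\pi\tr(R\,Y_{12}Y_2^{-1}\,\tp Y_{12})\big)$$
is a constant multiple of $|f|^2\det Y_2^{k-t/2}$, which is thus invariant under $\Sp(2h,\Z)$. The displayed function is bounded: to see this, compute $\phi_R$ as a Fourier integral at $Y_1=1_t+Y_{12}Y_2^{-1}\,\tp Y_{12}$ and use that $\|F\|$ is bounded. By Lemma~\ref{vectors}, the possible $\phi_R$ form a space of dimension at most $(1+o(1))(2Kk)^{th}v_hk^{d_h}$, uniformly in $R$. For $h=0$ this bound is trivial.

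Since $d_t+th+d_h=d_g$, the conditions of size $t$ contribute at most $g^{t^2/4}(v_h/v_g)\exp O(gt)$ to the cost. We conclude by \eqref{volumes} and the inequality $\frac12(g^2-h^2)-\frac14t^2=t(g-\frac34t)\geq\frac14gt$.
\end{proof}

\subsection{Conditions along a fixed locus}

Let $\sigma\in\Sigma$ and let $\D_\sigma\subset\Sg_g$ be its fixed locus. On $\D_\sigma$ we have an orthogonal decomposition $\E=\bigoplus_{a\in\Q/\Z}\E_a$, where $\sigma$ acts on $\E_a$ by $\e(a)$. We call the family of ranks $(g_a)$ the \emph{type} of $\sigma$. The eigenvalue $\e(a)$ has multiplicity $\mu_a:=g_a+g_{-a}$ on $V_\C$. The real centraliser of $\sigma$ is
$$\Sp(2g_0,\R)\times\Sp(2g_{1/2},\R)\times\prod_{0<a<1/2}U(g_a,g_{-a}),$$
and $\D_\sigma$ is its symmetric domain. Let $\Gamma_\sigma$ be the centraliser in $\Gamma$, put $X_\sigma:=\Gamma_\sigma\backslash\D_\sigma$, and let $c$ be the codimension of $\D_\sigma$.

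\begin{thm}[Cost of (V2)]\label{cost2}
The cost of (V2) for a single $\sigma$ is at most $v_g^{-1}\vol(X_\sigma)\,g^{-c}\exp O(gj)$.
\end{thm}
\begin{proof}
\emph{Step 1: the weights.} The conormal bundle of $\D_\sigma$ is the sum of the non-zero products $\E_a\E_b\subset\Sym^2\E$ over the unordered pairs $\{a,b\}$ with $a+b\neq0$. Call these bundles $\cN_1,\dots,\cN_q$ and their ranks $c_1,\dots,c_q$. In the bounded realisation of $\Sg_g$ centred at a point of $\D_\sigma$ the action of $\sigma$ is linear. It multiplies the coordinates belonging to $\cN_i$ by $\e(w_i)$, where $0<w_i<1$ and $w_i=w_{ab}\equiv\pm(a+b)$.

We have $w_{ab}^{-1}\leq2\pi/|1-\e(a+b)|$, and the right hand side exceeds 1. The product of the non-zero eigenvalues of $1-\sigma\otimes\sigma$ is a non-zero integer, and there are at most $(2g)^2-(2g-j)^2\leq4gj$ of them. Taking the product over the ordered pairs that occur, we obtain
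\begin{equation}\label{weights}
\Pi:=\prod_{(a,b)}w_{ab}^{-\mu_a\mu_b}\leq(2\pi)^{4gj}.
\end{equation}

\emph{Step 2: the obstructions.} Put $m:=Kkj$. Let $\cJ$ be the ideal sheaf of $\D_\sigma$, and let $\cI$ be the sheaf of functions that vanish to order at least $dm$ on all germs as in (V2). A germ is equivariant precisely if each coordinate of weight $w$ lies in $u^{dw}\C\{u^d\}$, where the coordinates along $\D_\sigma$ have weight 0. Hence $\cI$ is generated by the monomials of total weight at least $m$ in the normal coordinates. It follows that $\cJ^t\subset\cI$ for large $t$ and that
$$\bigoplus_{t\geq0}\frac{\cI+\cJ^t}{\cI+\cJ^{t+1}}=\bigoplus_{\sum w_i\nu_i<m}\cN^\nu,\qquad\text{where }\cN^\nu:=\bigotimes_i\Sym^{\nu_i}\cN_i .$$
If a cusp form $F$ lies in $\cI+\cJ^t$, its class modulo $\cI+\cJ^{t+1}$ consists of $\Gamma_\sigma$-invariant sections of the bundles $\lambda^k\otimes\cN^\nu$ with $\sum\nu_i=t$. These sections are bounded by Cauchy's estimates, since $\|F\|$ is bounded and $\D_\sigma$ is homogeneous. So the codimension of (V2) is at most $\sum_\nu\dim\mathcal W_\nu$, where $\mathcal W_\nu$ is the space of bounded invariant sections of $\lambda^k\otimes\cN^\nu$.

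\emph{Step 3: Riemann--Roch.} Take a neat normal subgroup of finite index in $\Gamma_\sigma$. It gives a Galois cover $X'\to X_\sigma$, of degree $\delta$ say, with a smooth projective toroidal compactification $\overline X$. By \cite{Mu77} our bundles have canonical extensions to $\overline X$, bounded sections extend, and Chern numbers are integrals of the invariant Chern forms. The extension of $\E$ is nef by the semi-positivity theorem \cite{Ka}. Hence so are $\lambda$ and the direct summands $\cN_i$ of $\Sym^2\E$.

Let $P$ be the fibre product over $\overline X$ of the projective bundles of quotients $\PP(\cN_i)$, with tautological classes $H_i$. Its dimension is $d_g-q$. The divisor $D_\nu:=k\lambda+\sum\nu_iH_i$ is nef, and $\mathcal W_\nu\subset H^0(P,D_\nu)$. Choose a basis $t_1,\dots,t_\delta$ of $\C(X')$ over $\C(X_\sigma)$. The matrix of Galois conjugates of this basis is invertible. So $(f_i)\mapsto\sum t_if_i$ embeds $\mathcal W_\nu^{\oplus\delta}$ in $H^0(P,D_\nu+H)$ for a divisor $H$ that does not depend on $k$ and $\nu$. We may assume $H-K_P$ to be ample. Kodaira vanishing and Riemann--Roch then give
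$$\delta\dim\mathcal W_\nu\leq\frac{D_\nu^{d_g-q}}{(d_g-q)!}+o(1)k^{d_g-q},$$
uniformly for $\sum w_i\nu_i<m$.

The Chern form of $H_i$ is the sum of the Fubini--Study form of the fibre and the curvature form $\Theta(x_i)$ of $\cN_i$ at the corresponding unit vector $x_i$. With $l:=\dim\D_\sigma=d_g-c$ we therefore have
\begin{equation}\label{RR}
\dim\mathcal W_\nu\leq k^l\vol(X_\sigma)\,Q\prod_i\frac{\nu_i^{c_i-1}}{(c_i-1)!}+o(1)k^{d_g-q}.
\end{equation}
Here $Q$ is any upper bound for the determinants, relative to $\omega$, of the Hermitian forms $\omega+\sum_i\frac{\nu_i}k\Theta(x_i)$ on the tangent spaces of $\D_\sigma$.

\emph{Step 4: the determinant.} Regard $x_i$ as a symmetric matrix with respect to an orthonormal basis of eigenvectors in $\E$. By Notation~\ref{notation} we have $\Theta(x_i)(\eta)=2\tr(\eta x_ix_i^*\eta^*)$. The Hermitian form in question is thus
$$\eta\mapsto\tr\big(\eta(1+A)\eta^*\big),\qquad A:=\frac2k\sum_i\nu_ix_ix_i^* .$$
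The matrix $A$ is block diagonal. Its block on $\E_a$ is a sum $A_a=\sum_bA_{ab}$ of semi-positive matrices with $\operatorname{rank}A_{ab}\leq g_b$ and $\tr A_{ab}\leq2\nu_{ab}/k$.

The tangent space of $\D_\sigma$ embeds isometrically in $\bigoplus_a\Hom(\E_a,\E_{-a}^\vee)$. On this larger space our form has determinant $\prod_a\det(1+A_a)^{g_{-a}}$. All its eigenvalues are at least 1, so restriction to a subspace cannot increase the determinant. We now use $\det(1+A'+A'')\leq\det(1+A')\det(1+A'')$ for semi-positive matrices, and $1+x\leq w^{-1}e^{wx}$ for $x\geq0$ and $0<w\leq1$. This gives
$$\prod_a\det(1+A_a)^{g_{-a}}\leq\prod_{(a,b)}w_{ab}^{-g_{-a}g_b}\exp\big(2g\,w_{ab}\nu_{ab}/k\big)\leq\Pi\,e^{4Kgj}=:Q .$$

\emph{Step 5: summation.} Dirichlet's integral gives
$$\sum_{\sum w_i\nu_i<m}\ \prod_i\frac{\nu_i^{c_i-1}}{(c_i-1)!}=(1+o(1))\frac{m^c}{c!}\prod_iw_i^{-c_i}\leq(1+o(1))\,k^c\,\frac{(Kj)^c}{c!}\,\Pi .$$
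The error terms in \eqref{RR} add up to $o(1)k^{d_g}$. Since $(Kj)^c/c!\leq g^{-c}e^{Kgj}$, the theorem follows from \eqref{weights}.
\end{proof}

\section{Volumes of the fixed loci}

Condition (V2) depends only on the $\Gamma$-conjugacy class of $\sigma$, so we have to sum $\vol(X_\sigma)$ over these classes. They are the isomorphism classes of the pairs $(\Lambda,\sigma)$. Throughout this section $g$ is large.

\begin{defi}[Mass]
Let $M$ be a lattice in a rational symplectic space with an automorphism $\sigma$ of finite order; we do not require $\sigma M=M$. Let $\Aut(M)$ be the group of symplectic automorphisms of $M$ that commute with $\sigma$. The \emph{mass} of $M$ is $\mass(M):=\vol(\Gamma'\backslash\D_\sigma)/[\Aut(M):\Gamma']$, where $\Gamma'$ is any torsion-free subgroup of finite index.
\end{defi}

\subsection{Hermitian lattices}

Let $n\geq3$, let $E$ be the $n$th cyclotomic field, $\cO$ its ring of integers and $E^+$ its maximal real subfield. The action of $\sigma$ makes $V_n$ an $E$-vector space, of dimension $\mu$ say. Put $\rho:=\mu\varphi(n)\leq2g$. We shall often use that $n^{\mu\rho}=\exp O(\rho^2)$.

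The symmetric form $(x,y):=\langle x,(\sigma-\sigma^{-1})y\rangle$ is the trace of a Hermitian form $h$ over $E$. An $\cO$-lattice is even for $(\ ,\ )$ precisely if all its values $h(x,x)$ lie in the inverse different of $E^+$, because the norms from $\cO$ span the ring of integers of $E^+$. The maximal $\cO$-lattices with this property in a given Hermitian space form a single genus \cite[\S4]{Sh}. We simply call them \emph{maximal}. By the discriminant of $M$ we mean $[M^*:M]$, where $M^*$ is the dual lattice for $(\ ,\ )$.

\begin{lem}[Mass of the maximal lattices]\label{hermitian}
Fix the numbers $g_a$ for all $a$ of order $n$, and let $\kappa_n$ be the sum of their squares. Let $1\leq L\leq\exp(g^2)$. There are finitely many isomorphism classes of maximal lattices of this type with discriminant at most $L$, and their total mass is at most $g^{\kappa_n/2}L^{\mu+2}\exp O(g\rho)$.
\end{lem}
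\begin{proof}
The type fixes the signatures of $h$. By Landherr's theorem the Hermitian space is then determined by the local classes of its determinant. At the places that are unramified in $E/E^+$ these can be read off from the index ideal of $M$ in $M^*$. At most one finite place is ramified, and the product formula determines the class there. By Lemma~\ref{sublattices} there are thus at most $3^{\varphi(n)}L^2$ genera, each with finitely many classes. It remains to bound the mass of the genus of one lattice $M$ by $g^{\kappa_n/2}L^\mu\exp O(g\rho)$.

Let $G$ be the unitary group, regarded as a group over $\Q$ of dimension $\mu\rho/2$. The order $\mathcal R:=\End_\cO(M)\cap\End_\cO(M^*)$ is stable under the adjoint involution, and the equation $x^*x=1$ in $\mathcal R$ defines a model of $G$ over $\Z$. Its Lie algebra is the skew part $\mathcal R^-$, and $G(\Z_p)$ is the stabiliser of $M\otimes\Z_p$. We use the measures defined by a generator of the top exterior power of the dual of $\mathcal R^-$, and denote the volume of $G(\Z_p)$ by $\beta_p$. The Tamagawa number of $G$ is 2 (\cite{We}, \cite{On}). So the covolumes in $G(\R)$ of the groups $\Aut(M')$, for $M'$ in the genus, add up to
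\begin{equation}\label{tamagawa}
2L(1,\chi)\prod_p\big(L_p(1,\chi)\beta_p\big)^{-1},
\end{equation}
where $\chi$ is the quadratic character of $E/E^+$.

Put $D:=2n[M^*:M]$. For $p\nmid D$ we have $L_p(1,\chi)\beta_p=\prod_{v|p}\prod_{i=2}^\mu(1-\chi(v)^iq_v^{-i})$, where $v$ runs through the places of $E^+$ and $q_v$ is the norm of $v$. These primes contribute at most $3^{\varphi(n)}$. For every odd $p$ the model is smooth, since $x\mapsto x+x^*$ maps $\mathcal R\otimes\Z_p$ onto its symmetric part. Its special fibre has reductive rank at most $\rho$, so $\beta_p\geq(1-1/p)^\rho$. The exponential map on $4\mathcal R^-\otimes\Z_2$ shows that $\beta_2\geq4^{-\dim G}$. Moreover $L_p(1,\chi)\geq(1-1/p)^\rho$ and $\prod_{p|D}(1-1/p)^{-1}\leq1+\log_2D=O(g^2)$. Finally, $L(1,\chi)$ is a product of $\varphi(n)/2$ Dirichlet $L$-values, each of modulus at most $2+\log n$. Altogether, \eqref{tamagawa} is at most $\exp O(g\rho)$.

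We now convert this into our normalisation. For the form $\tr_\Q(xy)$, the discriminant of $\End_\cO(M)$ is the $\mu^2$th power of that of $E$ up to sign, and so at most $n^{\mu\rho}$ in absolute value. The index of $\mathcal R$ in $\End_\cO(M)$ is at most $L^\mu$, because $\mathcal R$ contains $\Hom_\cO(M^*,M)$. The symmetric and skew parts of $\mathcal R$ are orthogonal integral lattices whose sum contains $2\mathcal R$. Hence $\mathcal R^-$ has covolume at most $(4n)^{\mu\rho/2}L^\mu$ for the Riemannian metric defined by the trace form and a Cartan involution.

To pass from $G(\R)$ to its symmetric domain we divide by the volume of the maximal compact subgroup $\prod U(g_a)$. In this metric $U(t)$ has volume at least $(2\pi)^{t(t+1)/2}/\prod_{i<t}i!\geq g^{-t^2/2}$ for $t\leq g$, which accounts for the factor $g^{\kappa_n/2}$. The quotient metric is $\omega$ times an absolute constant, and this changes the volume by $\exp O(\mu\rho)$.
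\end{proof}

\subsection{Summation over the conjugacy classes}

\begin{thm}[Total volume]\label{total}
There are finitely many $\Gamma$-conjugacy classes in $\Sigma$. Those of a given type $(g_a)$ satisfy
$$\sum_\sigma\vol(X_\sigma)\leq v_{g_0}\,g^{\kappa/2}\exp O(gj\log\log g),\qquad\text{where }\kappa:=\sum_{a\neq0}g_a^2 .$$
\end{thm}
\begin{proof}
The subgroup of $\Gamma_\sigma$ that acts trivially on $\D_\sigma$ is finite and acts by $\pm1$ on $V_1$. A finite subgroup of $\GL(j,\Q)$ embeds in $\GL(j,\Z/3)$, so $\vol(X_\sigma)\leq2\cdot3^{j^2}\mass(\Lambda)$. It is therefore enough to bound the sum of the masses.

Choose a monodromy element $\gamma$ with semisimple part $\sigma$. By Lemma~\ref{glue}(b) we have $[\Lambda:\bigoplus\Lambda_n]\leq I$ for a number $I=\exp O(j\log\log g)$ that depends only on $g$ and $j$. In particular, the Gram determinant of $\langle\ ,\ \rangle$ on $\Lambda_n$ is at most $I^2$. Consider only those $n$ with $V_n\neq0$. Put $\rho_n:=\dim V_n$, $\mu(n):=\rho_n/\varphi(n)$, $L_n:=I$ for $n\leq2$, and $L_n:=(2n^2)^{\rho_n}I^2$ for $n\geq3$. Then $L_n\leq\exp(g^2)$. Since $\sum\mu(n)\leq2g$ and $\sum_{n\geq3}\rho_n\leq j$, we also have
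\begin{equation}\label{small}
\prod_nL_n^{\mu(n)}\leq\exp O(gj\log\log g).
\end{equation}

We attach to $\Lambda$ a lattice $M=\bigoplus M_n$. For $n\leq2$ put $M_n':=\Lambda_n$ and let $M_n\supset M_n'$ be a unimodular symplectic lattice. For $n\geq3$ put $M_n':=n\Z[\sigma]\Lambda_n$. On $V_n$ we have $nN=\gamma^n-1$ and $\sigma^i=\gamma^i(1-iN)$, so
$$n\Lambda_n\subset M_n'\subset\Lambda_n .$$
Because $(x,x)=2\langle x,\sigma x\rangle$, the $\cO$-lattice $M_n'$ is even. Its discriminant is at most $L_n$. Let $M_n\supset M_n'$ be maximal. In all cases $[M_n:M_n']\leq L_n$. By \eqref{volumes}, Lemma~\ref{hermitian} and \eqref{small}, there are finitely many isomorphism classes of such $M$, and
\begin{equation}\label{massM}
\sum_M\mass(M)\leq v_{g_0}\,g^{\kappa/2}\exp O(gj\log\log g).
\end{equation}

Now fix $M$ and $\sigma$, and let $\mathcal L$ be the set of all lattices $\Lambda\subset M\otimes\Q$ from which $M$ can arise in this way. We count $\mathcal L$ in three steps.

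First, by Lemma~\ref{sublattices} there are at most $3^{\varphi(n)}L_n^{\mu(n)+1}$ choices for $M_n'$.

Second, let $n\geq3$. The element $\gamma$ acts $\cO$-linearly on $n^{-1}M_n'/M_n'$, which is free of rank $\mu(n)$ over $\cO/n$. There are at most $n^{\mu(n)\rho_n}$ possibilities for this action. On $\Lambda_n\cap\ker N$, and on the quotient of $\Lambda_n$ by this sublattice, $\gamma$ acts as $\sigma$. Both are therefore projective $\cO$-modules, and their ranks add up to $\mu(n)$. Hence $\Lambda_n/n\Lambda_n$, and with it the subgroup $\Lambda_n/M_n'$ of $n^{-1}M_n'/M_n'$, is generated by $\mu(n)$ elements over $\Z[\gamma]$. This leaves at most $n^{2\mu(n)\rho_n}\leq L_n^{\mu(n)}$ choices for $\Lambda_n$.

Third, Lemma~\ref{sublattices} applied to the dual lattices shows that $\bigoplus\Lambda_n$ has at most $3I^{2g+1}$ overlattices of index at most $I$.

Together with \eqref{small} this gives $|\mathcal L|\leq\exp O(gj\log\log g)$. The group $\Aut(M)$ acts on $\mathcal L$, and $\mass(\Lambda)$ is at most $\mass(M)$ times the length of the orbit of $\Lambda$. So the classes represented in $\mathcal L$ have total mass at most $|\mathcal L|\mass(M)$, and the theorem follows from \eqref{massM}.
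\end{proof}

\section{Hyperbolicity results}

We first add up the costs.

\begin{thm}[Existence of deep cusp forms]\label{existence}
For every $K\geq1$ and all $g$ that are sufficiently large in terms of $K$, there is a non-zero $K$-deep cusp form.
\end{thm}
\begin{proof}
By Theorems~\ref{cost2} and~\ref{total} and by \eqref{volumes}, the cost of (V2) for all $\sigma$ of type $(g_a)$ is at most $g^{-\alpha}\exp O(gj\log\log g)$, where $\alpha:=c+\frac12(g^2-\sum_ag_a^2)$. We have $c\geq\frac12(g^2-\sum_ag_ag_{-a})$. Furthermore $\mu_0=2g-j$, and $\mu_a\leq g$ for $a\neq0$; for $a=\frac12$ this uses $\mu_{1/2}\leq\mu_0$. Thus $\mu_a\leq2g-j/2$ for all $a$, and
$$\alpha\geq g^2-\tfrac12\sum_ag_a\mu_a\geq\tfrac14gj .$$
A type with given $j$ is determined by a list of $j/2$ roots of unity of order at most $8g^2$, so there are at most $g^{O(j)}$ of them. Including the bound of Theorem~\ref{cost1}, the total cost of (V1) and (V2) is at most
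$$\sum_{t=1}^{2g}\exp\Big(-gt\big(\tfrac14\log g-O(\log\log g)\big)\Big).$$
This is less than 1 for large $g$.
\end{proof}

The other ingredient is the curvature of the functions $P_p$. These play the role of the iterated Kodaira--Spencer maps of Viehweg and Zuo \cite{VZ}. Since they are not smooth, we say that a function $u$ on a disc satisfies $\partial\bar\partial u\geq b$ at a point if, near that point, it has a smooth minorant which agrees with $u$ there and satisfies this inequality there. By the maximum principle, a continuous function with values in $[-\infty,\infty)$ is subharmonic (or identically $-\infty$) if $\partial\bar\partial u\geq0$ wherever it is finite.

\begin{lem}[Curvature]\label{curvature}
Let $\tau:\Delta\to\Sg_g$ be holomorphic, $\eta:=\tau'(0)$, and let $\xi$ be a holomorphic vector field along $\tau$ with $P_p(\xi(0))>0$. Let $e_1,\dots,e_g$ be an orthonormal basis of $\E_{\tau(0)}$ in which $\xi(0)$ is the diagonal matrix with entries $s_1,\dots,s_g$. Then
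$$\partial\bar\partial\log P_p(\xi)\geq2\sum_{i\leq p}|\eta e_i|^2\quad\text{at }0.$$
\end{lem}
\begin{proof}
Extend the $e_i$ to holomorphic sections whose covariant derivatives vanish at $0$. The number $s_1\cdots s_p$ is the operator norm of $\bigwedge^p\xi$, so
$$\log P_p(\xi)\geq\log\big|\det(\xi(e_i,e_l))_{i,l\leq p}\big|^2-2\log|e_1\wedge\dots\wedge e_p|^2,$$
with equality at $0$. The first term on the right is harmonic near $0$. By Notation~\ref{notation}, applying $\partial\bar\partial$ to $-\log|e_1\wedge\dots\wedge e_p|^2$ at $0$ gives $\sum_{i\leq p}|\eta e_i|^2$.
\end{proof}

We can now prove the theorem from the introduction. The route to general type through the cotangent bundle is that of \cite{Br}. Combining the $P_p$ with suitable coefficients into one Finsler metric is an idea of To and Yeung \cite{TY}; see also \cite{De}.

\begin{thm}[Green--Griffiths--Lang for large genus]\label{main}
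Let $0<\eps\leq\frac12$ and let $g$ be so large that there is a non-zero $(12/\eps)$-deep cusp form $F$. Then its zero set $Z\subset\A_g^*$ has the properties (a), (b) and (c).
\end{thm}
\begin{proof}
Scale $F$ so that $W:=\|F\|^{2\eps/k}\leq1$. Outside $Z$ the Levi form of $\log W$ is $-\eps\omega$. The set $Z$ contains the boundary. By (V2), applied to constant germs, it also contains all points with a stabiliser other than $\{\pm1\}$. So $\Sg_g\to\A_g$ is an unramified covering over $U:=\A_g^*\setminus Z$, and Theorem~\ref{orbit} applies to every holomorphic map $(\Delta\setminus\{0\})\times\Delta^l\to U$. If the monodromy is trivial, the lift to $\Sg_g$ extends holomorphically over $z=0$. Otherwise we have Corollary~\ref{local}.

\smallskip
\emph{Properties (a) and (c).} Let $X$ be smooth, projective and connected, and let $f:X\to\A_g^*$ be non-constant with $f(X)\not\subset Z$. Let $p\geq1$ be the largest rank of a form $df(\xi)$ over $f^{-1}(U)$. Put $\beta:=2$ if $X$ is a curve and $\beta:=1$ otherwise. We claim that the class
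\begin{equation}\label{psef}
p\,\cO(1)-(\beta-\eps)f^*\lambda
\end{equation}
on the bundle of tangent lines of $X$ is pseudo-effective.

Let $df(\xi)$ have rank $p$, and let $\eta$ be the image of another tangent vector at the same point. All minors of size $p+1$ of $df(\xi)+t\eta$ vanish. Their terms linear in $t$ show that $\eta(e_i,e_l)=0$ for $i,l>p$, in the basis of Lemma~\ref{curvature}. As $\eta$ is symmetric, we get $2\sum_{i\leq p}|\eta e_i|^2\geq\omega(\eta)$. On a curve $\eta$ is a multiple of $df(\xi)$, and the left hand side equals $2\omega(\eta)$.

Choose $a$ such that $\lambda^a$ is a globally generated line bundle, and let $G$ be a modular form of weight $a$. Lemma~\ref{curvature} and the last paragraph show that
$$u_G(\xi):=\log\big(W\cdot P_p(df(\xi))\big)+\frac{\beta-\eps}a\log\|G\|^2$$
is plurisubharmonic on the part of the tangent bundle of $X$ over which $FG\neq0$. Consider a smooth point of the reduced divisor $f^{-1}(Z)$. If the monodromy there is trivial, $u_G$ is clearly locally bounded above. If not, the same follows from Corollary~\ref{local}, since $\|G\|$ grows at most like a power of $|\log|z||$. So $u_G$ extends plurisubharmonically over these points, and then over the remaining set of codimension at least 2. The functions $u_G$ are the local weights of a singular metric with positive curvature current on \eqref{psef}. This proves the claim.

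For a curve of genus $q$ the claim reads $p(2q-2)\geq(2-\eps)\deg f^*\lambda>0$. As $p\leq g$ and $2/(2-\eps)\leq1+\eps$, this gives (c).

If $X$ is a desingularisation of a subvariety, then $f^*\lambda$ is big on $X$. Hence $\cO(1)+bf^*\lambda$ is big for large $b$. Adding a suitable multiple of \eqref{psef} shows that $\cO(1)$ is big, so some symmetric power of $\Omega^1_X$ contains an ample line bundle. Campana and P\u aun \cite{CP} proved that a projective manifold is of general type if a tensor power of its cotangent bundle contains a big line bundle. This gives (a).

\smallskip
\emph{Property (b).} Let $f:\Delta\to\A_g^*$ be holomorphic with $f(\Delta)\not\subset Z$. Outside the discrete set $f^{-1}(Z)$ define
$$\nu_p:=g^p\big(W\cdot P_p(f')\big)^{1/p},\qquad\nu:=\max_{1\leq p\leq g}\nu_p .$$
At the points of $f^{-1}(Z)$ the function $\nu$ tends to $0$. This is Corollary~\ref{local} if the monodromy is non-trivial, and otherwise it holds because $F$ vanishes there. So $\nu$ is continuous on $\Delta$.

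Consider a point where $\nu=\nu_p>0$, and let $s_i$ be the singular values of $f'$. We have $\nu_p\leq g^ps_1^2$. If $p<g$, the inequality $\nu_{p+1}\leq\nu_p$ gives
$$s_{p+1}^2=\frac{(\nu_{p+1}/g^{p+1})^{p+1}}{(\nu_p/g^p)^p}\leq\frac{\nu_p}{g^{2p+1}}\leq\frac{s_1^2}g .$$
Hence $\sum_{i>p}s_i^2\leq s_1^2$, and so $2\sum_{i\leq p}s_i^2\geq\omega(f')$. This also holds for $p=g$. By Lemma~\ref{curvature}, at this point
$$\partial\bar\partial\log\nu\geq\frac{1-\eps}p\,\omega(f')\geq\frac{\nu}{2g^{g+1}} .$$
Following Ahlfors, we apply this at a maximum of $(R^2-|z|^2)^2\nu$ on $|z|\leq R$ and let $R\to1$. We obtain
$$W\cdot\omega(f')\leq\nu_1\leq\nu\leq4g^{g+1}(1-|z|^2)^{-2}.$$
Now $W\omega$ is a positive definite metric on $U$. A chain of discs from a point $x\in U$ to a point $x'\neq x$ has to leave a fixed small ball around $x$ in $U$. By the last inequality its Poincar\'e length is bounded below by a positive constant. This proves (b).
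\end{proof}

We close with two consequences.

\begin{cor}[Other models and level structures]
Let $g$ be sufficiently large and let $X$ be a projective variety with a dominant, generically finite rational map to $\A_g^*$. Then the non-constant entire curves of $X$, and its subvarieties of positive dimension that are not of general type, lie in one proper closed subset. This applies to every projective model of $\Gamma'\backslash\Sg_g$, for every subgroup $\Gamma'\subset\Sp(2g,\Z)$ of finite index.
\end{cor}
\begin{proof}
Take the complement of a dense open set on which the map is defined, is quasi-finite and avoids $Z$. An entire curve or a subvariety that meets this open set has an image of the same dimension, to which Theorem~\ref{main} applies.
\end{proof}

\begin{cor}[Abelian varieties over function fields]
For sufficiently large $g$ there is a non-zero cusp form for $\Sp(2g,\Z)$ that vanishes on every non-isotrivial principally polarised abelian variety of dimension $g$ over the function field of a complex curve of genus 0 or 1.
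\end{cor}
\begin{proof}
Since $\lambda$ is ample, property (c) forces $q\geq2$.
\end{proof}

\begin{rem}
The Arakelov inequality for a semistable family with $s$ singular fibres is $\deg f^*\lambda\leq g(q-1)+\frac12gs$. Property (c) removes the term $\frac12gs$, at the price of the factor $1+\eps$, and needs no hypothesis on the singular fibres. The set $Z$ cannot be replaced by the boundary, since it must contain, for example, the loci of hyperelliptic and trigonal Jacobians, which are covered by rational curves.
\end{rem}

\begin{rem}
The constants in the proof of Theorem~\ref{existence} are effective, but our estimates are generous and we have not computed the resulting bound on $g$. It is very large, and the conjecture remains open for $g$ between 7 and this bound.
\end{rem}

\section{Appendix: Technical lemmata}

\begin{lem}\label{vectors}
Let $h\geq1$ and $\kappa>0$. Let $\mathcal M$ be a vector space of holomorphic maps $f:\Sg_h\to\C^q$, for each of which $|f|^2\det Y^\kappa$ is bounded and invariant under $\Sp(2h,\Z)$. Then $\dim\mathcal M\leq q\,v_h(\kappa+C_h)^{d_h}$, where $C_h$ depends only on $h$.
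\end{lem}
\begin{proof}
Put $l:=d_h$. Choose modular forms $G_0,\dots,G_l$ of some weight $a$ without a common zero on $\A_h^*$. They define a finite map $\pi:\A_h^*\to\PP^l$ of degree $\delta=a^l\,l!\,v_h$. On Siegel's fundamental domain both $\sum|G_i|^2$ and $\det Y$ are bounded away from zero, and hence so is $\sum\|G_i\|^2$.

Let $\Omega\subset\C^l=\{x_0\neq0\}$ be a dense Zariski open set which misses the image of the boundary and over which $\Sg_h\to\PP^l$ is unramified. Put $t:=\kappa/a$. For $0\neq f\in\mathcal M$ the function
$$u(x):=\log\sum_{\pi([\tau])=x}|f(\tau)|^2\,|G_0(\tau)|^{-2t}$$
is well defined and plurisubharmonic on $\Omega$. It is at most $t\log(1+|x|^2)+C$, so it extends to $\C^l$ with the same bound. Fix $x'\in\Omega$. The maximum of $u$ on the sphere $|x-x'|=e^s$ is a convex function of $s$, and its slope is therefore at most $2t$ everywhere. Consequently $f$ cannot vanish to order greater than $t$ at all $\delta$ points over $x'$. Thus
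\[\dim\mathcal M\leq q\,\delta\binom{\lfloor t\rfloor+l}{l}\leq q\,v_h(\kappa+al)^l.\qedhere\]
\end{proof}

\begin{lem}\label{sublattices}
Let $E$ be a number field of degree $\delta$ and $M$ a projective module of rank $\mu$ over its ring of integers. Then $M$ has at most $3^\delta L^{\mu+1}$ submodules of index at most $L$.
\end{lem}
\begin{proof}
The sum of $[M:M']^{-s}$ over all submodules of finite index is $\prod_{i=0}^{\mu-1}\zeta_E(s-i)$, as one sees from the Hermite normal form at each prime. At $s=\mu+1$ this is at most $\prod_{i\geq2}\zeta(i)^\delta<3^\delta$.
\end{proof}

\begin{lem}\label{glue}
For every monodromy element we have
\begin{itemize}
\item[(a)] $[\pr_1\Lambda:\Lambda_1]\leq4^j$,
\item[(b)] $\log[\Lambda:\bigoplus_n\Lambda_n]=O(j\log\log g)$ for $g\geq3$.
\end{itemize}
\end{lem}
\begin{proof}
(a) Put $V':=\bigoplus_{n>1}V_n$, with projection $\pr'$, and $\Lambda':=\Lambda\cap V'$. Both $\pr_1\Lambda/\Lambda_1$ and $\pr'\Lambda/\Lambda'$ are isomorphic to $\Lambda/(\Lambda_1\oplus\Lambda')$. The map $(\gamma-1)^2$ kills $V_1$, so it sends $\pr'\Lambda$ into $\Lambda'$. The index is therefore at most $|\det((\gamma-1)|_{V'})|^2\leq4^j$.

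(b) Put $\Lambda_{\leq n}:=\Lambda\cap\bigoplus_{n'\leq n}V_{n'}$ and $Q_n:=\prod_{n'<n}\Phi_{n'}$. The index in question is the product of the numbers $[\pr_n\Lambda_{\leq n}:\Lambda_n]$. As in (a), the map $Q_n(\gamma)^2$ sends $\pr_n\Lambda_{\leq n}$ into $\Lambda_n$, so the $n$th factor is at most $|\det(Q_n(\gamma)|_{V_n})|^2$.

Let $\zeta$ be a primitive $n$th root of unity. For $n'<n$ the number $\Phi_{n'}(\zeta)$ is a unit unless $n'$ divides $n$. Differentiating $x^n-1$ thus shows that $Q_n(\zeta)$ is $n/\Phi_n'(\zeta)$ up to a unit. By the formula for the cyclotomic discriminant, its norm has absolute value $\prod_{p|n}p^{\varphi(n)/(p-1)}$. Hence
$$\log\Big[\Lambda:\bigoplus_n\Lambda_n\Big]\leq2\sum_{n>1}\dim V_n\sum_{p|n}\frac{\log p}{p-1}.$$
In the inner sum, the primes $p\leq\log g$ contribute $O(\log\log g)$ by Mertens' estimate. The others contribute $O(1)$, because $n\leq8g^2$.
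\end{proof}

\end{document}
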